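\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.25in,vmargin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\ad}{ad}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

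\title{The optimal genus for generating the Johnson filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Church and Putman showed that the $k^{\text{th}}$ term $\I_g^1(k)$ of the Johnson filtration is generated by elements supported on homologically standard subsurfaces of genus at most some constant $G_k$. We determine the best constant: $G_k=k+2$ works for every $g$, and no smaller value works for any $g\geq k+2$. The same holds for the lower central series of the Torelli group and for both mod-$p$ Johnson filtrations. If arbitrary subsurfaces are allowed, we show that genus $\lfloor k/2\rfloor+2$ suffices up to finite index in every quotient $\I_g^1(k)/\I_g^1(m)$, which is within $2$ of the Church--Putman lower bound.
\end{abstract}

\section{Introduction}

This paper finds the smallest constant for which the generation theorem of Church and Putman \cite{CP} for the Johnson filtration is true.

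\para{Mapping class group}
Write $\Mod_g^1$ for the mapping class group of a compact oriented surface $\Sigma_g^1$ of genus $g$ with one boundary component. It acts on the free group $\pi=\pi_1(\Sigma_g^1)$, based on the boundary. Let $\gamma_1(\pi)\supset\gamma_2(\pi)\supset\cdots$ be the lower central series. The \emph{Johnson filtration} consists of the kernels $\I_g^1(k)$ of the actions on $\pi/\gamma_{k+1}(\pi)$. Its first term is the \emph{Torelli group} $\I_g^1$.

Choose a symplectic basis $a_1,b_1,\ldots,a_g,b_g$ of $\HH_1(\Sigma_g^1;\Z)$. Following \cite{CP}, a connected subsurface with one boundary component is called \emph{homologically standard} if its first homology is spanned by $\{a_i,b_i\mid i\in I\}$ for some set $I$.

\para{Earlier work}
Johnson found generators for $\I_g^1(1)$ and $\I_g^1(2)$ that live on subsurfaces of genus at most $2$ \cite{JohnsonFirst,JohnsonII}. Church and Putman \cite{CP} proved that for each $k$ there is a constant $G_k$, independent of $g$, such that elements supported on homologically standard subsurfaces of genus at most $G_k$ generate $\I_g^1(k)$. They also showed that $G_k\geq k/2$. Their argument rests on the Noetherian property of FI-modules \cite{CEFN} and gives no upper bound.

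Since then, Ershov--He \cite{EH} and Church--Ershov--Putman \cite{CEP} have proved that $\I_g^1(k)$ is finitely generated when $g$ is large compared to $k$, and Patzt \cite{Patzt} has proved rational representation stability for the graded quotients. These results do not bound $G_k$, and the recent account in \cite{PutmanH2} still leaves the constant unspecified. Inserting the regularity theorem of Church--Ellenberg \cite{CE} into the argument of \cite{CP} would give a bound quadratic in $k$.

\para{The optimal bound}
Our main result is the following.

\begin{maintheorem}[Optimal generators for the Johnson filtration]
\label{thm:main}
For all $k\geq1$ and all $g\geq1$, the group $\I_g^1(k)$ is generated by its elements that are supported on homologically standard subsurfaces of genus at most $k+2$. For every $g\geq k+2$, this becomes false if $k+2$ is replaced by $k+1$.
\end{maintheorem}

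In fact, for $g\geq k+2$ we show that $\I_g^1(k)$ is the normal closure in the Torelli group of $\binom{g}{k+2}$ copies of $\I_{k+2}^1(k)$. The proof has two by-products.

\begin{maintheorem}[Lower central series]
\label{thm:lcs}
Theorem~\ref{thm:main} remains true with $\gamma_k(\I_g^1)$ in place of $\I_g^1(k)$.
\end{maintheorem}

\begin{maintheorem}[Integral stability of the Johnson image]
\label{thm:image}
Let $g'\geq g\geq k+2$, and let $\tau_k$ be the $k^{\text{th}}$ Johnson homomorphism. If $f\in\I_{g'}^1(k)$ and the tensor $\tau_k(f)$ involves only $a_1,b_1,\ldots,a_g,b_g$, then $\tau_k(f)\in\tau_k(\I_g^1(k))$.
\end{maintheorem}

\para{Mod-$p$ Johnson filtrations}
Let $p$ be a prime. The Stallings and Zassenhaus series of a group $\Gamma$ are given by
\[\gamma_1^S=\Gamma,\qquad \gamma_{n+1}^S=[\gamma_n^S,\Gamma](\gamma_n^S)^p,\qquad\text{and}\qquad\gamma_n^Z=\prod_{ip^j\geq n}\gamma_i(\Gamma)^{p^j}.\]
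Using them in place of the lower central series of $\pi$ yields Cooper's filtrations $\I_g^{1,S}(k)$ and $\I_g^{1,Z}(k)$; see \cite{Cooper}. A subsurface is \emph{$\Z/p$-homologically standard} if it satisfies the condition above with $\Z/p$ coefficients. The corresponding theorem of \cite{CP} has unspecified constants depending on $k$ and $p$. The best constant turns out not to depend on $p$.

\begin{maintheorem}[Optimal generators for the mod-$p$ filtrations]
\label{thm:modp}
For all primes $p$ and all $k,g\geq1$, each of $\I_g^{1,S}(k)$ and $\I_g^{1,Z}(k)$ is generated by its elements that are supported on $\Z/p$-homologically standard subsurfaces of genus at most $k+2$. For every $g\geq k+2$, this becomes false if $k+2$ is replaced by $k+1$.
\end{maintheorem}

\para{Arbitrary subsurfaces}
The lower bound $k/2$ of \cite{CP} applies to all subsurfaces with one boundary component, standard or not. It comes from a homomorphism from $\I_g^1(k)/\I_g^1(k+1)$ to a free abelian group, nonzero for $g>k$, that kills every element supported in genus less than $k/2$. We show that an obstruction of this kind cannot do much better.

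\begin{maintheorem}[Half the genus suffices rationally]
\label{thm:half}
Let $m>k\geq2$ and $g\geq3$. The elements of $\I_g^1(k)$ supported on subsurfaces with one boundary component and genus at most $\lfloor k/2\rfloor+2$ generate a finite-index subgroup of $\I_g^1(k)/\I_g^1(m)$.
\end{maintheorem}

\begin{remark}
We do not know whether these elements generate $\I_g^1(k)$ itself. For arbitrary subsurfaces, the best constant at the level of groups is only shown here to lie between $k/2$ and $k+2$.
\end{remark}

\para{Method}
We keep the inductive scheme of \cite{CP}. To pass from $k$ to $k+1$, one first generates the commutators $[\I_g^1,\I_g^1(k)]$, and then shows that the relations in $\I_g^1(k)/\I_g^1(k+1)$ come from small subsurfaces. To reach $k+2$, neither step may raise the genus by more than one.

For the first step we construct a generating set for the Torelli group in which the only problematic generators push a handle around the surface. Commutators with these can be decomposed inside a free group. For the second step we replace Noetherianity by a sharp theorem about symplectic submodules of tensor powers (Theorem~\ref{thm:algebra}). It uses no information about the image of $\tau_k$ beyond the inductive hypothesis.

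\para{Outline}
The algebraic theorem is proved in \S\ref{sec:algebra}. The generation statements of Theorems~\ref{thm:main} and \ref{thm:lcs} are proved in \S\ref{sec:mod}, along with Theorem~\ref{thm:image}, and \S\ref{sec:modp} treats the mod-$p$ filtrations. Optimality is proved in \S\ref{sec:lower}. Finally, \S\ref{sec:half} contains the proof of Theorem~\ref{thm:half}.

\section{Submodules of tensor functors}
\label{sec:algebra}

\subsection{Definitions and statement}

For a finite set $I\subset\N$, let $H_I$ be the lattice with symplectic basis $\{a_i,b_i\mid i\in I\}$ and form $\omega$. A map $H_I\to H_J$ is \emph{symplectic} if it preserves $\omega$. Examples are the \emph{relabelings} induced by injections $I\to J$, such as the transpositions $(ij)$. We write $[n]=\{1,\ldots,n\}$, and abbreviate $J\setminus\{i\}$ and $J\cup\{i\}$ to $J-i$ and $J+i$. We will use the following standard fact:
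\begin{equation}
\label{eq:normalgen}
\text{for $i\in I$, the normal closure of $\SL(H_{\{i\}})$ in $\Sp(H_I)$ is $\Sp(H_I)$.}
\end{equation}
Indeed, the transvections along primitive vectors are all conjugate and generate $\Sp(H_I)$.

\para{Tensor functors}
A \emph{tensor functor of degree $\leq d$} is a functor of the form
\[F(V)=\bigoplus_{n=0}^d C_n\otimes V^{\otimes n},\]
where the $C_n$ are finitely generated abelian groups; it is zero if $d<0$. Put $F_I=F(H_I)$, so that $F_I\subset F_J$ for $I\subset J$. The group $F_J$ is the direct sum, over $S\subset J$, of the span of the monomials in the $a_i$ and $b_i$ whose set of indices is exactly $S$. For $A\subset J$ define
\[F_{J,A}=\sum_{i\in A}F_{J-i}.\]
This is the sum of the summands with $S\not\supset A$. In particular $F_{J,J}=F_J$ when $|J|>d$.

A \emph{submodule} $M\subset F$ is a family of subgroups $M_I\subset F_I$ such that every symplectic map $H_I\to H_J$ carries $M_I$ into $M_J$. It is \emph{saturated} if $M_J\cap F_I=M_I$ whenever $I\subset J$.

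\para{Relations}
A \emph{relation} in $M$ on $J$ is a tuple $(x_j)_{j\in J}$ with $x_j\in M_{J-j}$ and $\sum_j x_j=0$. It is \emph{trivial} if, for some $i\neq j$, we have $x_i=-x_j\in M_{J-i-j}$ and all other entries vanish.

\begin{theorem}
\label{thm:algebra}
Let $M$ be a submodule of a tensor functor $F$ of degree $\leq d$, where $d\geq0$. Assume that $M_J=\sum_{j\in J}M_{J-j}$ whenever $|J|>d$. Then:
\begin{enumerate}
\item[(i)] $M_J\cap F_I=M_I$ whenever $I\subset J$ and $|I|\geq d$.
\item[(ii)] If $|J|\geq d+2$, every relation in $M$ on $J$ is a sum of trivial relations.
\end{enumerate}
\end{theorem}

Part (ii) says that $M$ is centrally stable starting at $d+1$, in the sense of \cite{PutmanCongruence,CP}.

\subsection{Saturated submodules}

For $y\in F(H_I\oplus\Z^2)$ and $j\notin I$, let $y[j]\in F_{I+j}$ be the image of $y$ under the standard identification of $\Z^2$ with $H_{\{j\}}$. Let $W\subset F$ be a submodule. An \emph{edge element} of $W_J$ of type $\{i,j\}$ is an element of $W_J$ of the form $y[i]-y[j]$ with $y\in F(H_{J-i-j}\oplus\Z^2)$. The individual terms $y[i]$ and $y[j]$ need not lie in $W_J$.

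Part (a) of the next lemma is a sharp symplectic version of the saturation property studied by Church--Ellenberg \cite{CE}; see \cite{CMNR,Bahran} for related bounds for FI-modules.

\begin{lemma}
\label{lem:saturated}
Let $W$ be a saturated submodule of a tensor functor $F$ of degree $\leq d$. Let $A\subset J$ and $x\in W_J\cap F_{J,A}$.
\begin{enumerate}
\item[(a)] If $|J|\geq d+1$, then $x\in\sum_{i\in A}W_{J-i}$.
\item[(b)] If $|J|=d$, then $x$ is the sum of an element of $\sum_{i\in A}W_{J-i}$ and of edge elements whose types lie in $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $d$. If $d<0$ or $A=\emptyset$ then $x=0$, so fix $j\in A$.

Let $F'(V)$ and $F''(V)$ be the summands of $F(V\oplus\Z^2)$ in which at least one, respectively at least two, of the tensor factors lie in $\Z^2$. They are tensor functors of degrees $\leq d-1$ and $\leq d-2$. Define
\[W'_I=\{y\in F'_I\mid y[r]\in W_{I+r}\},\qquad W''_I=\{y\in F''_I\mid y[r]-y[s]\in W_{I+r+s}\}.\]
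These do not depend on the choice of distinct $r,s\notin I$, and they are saturated submodules of $F'$ and $F''$.

Choose $\zeta\in\SL(H_{\{j\}})$ of trace $1$, and let $e=\zeta+\zeta^{-1}-1$ in the group ring. Then $e$ kills $H_{\{j\}}$. Hence it fixes the monomials with no factor of index $j$ and kills those with exactly one. It also preserves the number of factors of each index. We may therefore write
\[x-ex=x'[j],\qquad ex=x_0+x''[j],\]
with $x_0\in F_{J-j}$, with $x'\in F'_{J-j,A-j}$, and with $x''\in F''_{J-j,A-j}$. Since $ex\in W_J$, we have $x'\in W'_{J-j}$. Subtracting from $ex$ the result of relabeling $j$ by a new index shows that $x''\in W''_{J-j}$.

The inductive hypothesis applied to $x'$ shows that $x-ex$ has the required form, in case (a) as well as in case (b).

In both cases $|J-j|\geq(d-2)+1$, so (a) applies to $x''$. It gives $x''=\sum_{i\in A-j}y_i$ with $y_i\in W''_{J-i-j}$. Each $y_i[j]-y_i[i]$ is an edge element, and
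\[ex-\sum_{i\in A-j}\big(y_i[j]-y_i[i]\big)=x_0+\sum_{i\in A-j}y_i[i]\in W_J\cap F_{J-j}=W_{J-j}.\]
This proves (b).

In case (a), the set $K=J-i-j$ has more than $d-2$ elements, so $F''_K=F''_{K,K}$. By induction, $y_i$ is a sum of elements $y\in W''_{K-l}$ with $l\in K$. For each of these,
\[y[j]-y[i]=(y[j]-y[l])+(y[l]-y[i])\in W_{J-i}+W_{J-j}.\]
Since $i,j\in A$, this proves (a).
\end{proof}

A \emph{triangle relation} in $W$ on $J$ is a relation whose entries vanish except possibly for three of the form
\begin{equation}
\label{eq:triangle}
x_l=y[i]-y[j],\qquad x_i=y[j]-y[l],\qquad x_j=y[l]-y[i],
\end{equation}
where $y\in F(H_{J-i-j-l}\oplus\Z^2)$. The three entries are relabelings of one another, so every edge element of $W_{J-l}$ is the entry $x_l$ of a triangle relation.

\begin{lemma}
\label{lem:relations}
Let $W$ be as in Lemma~\ref{lem:saturated}. If $|J|\geq d+2$, every relation in $W$ on $J$ is a sum of trivial relations. If $|J|=d+1$, it is a sum of trivial relations and triangle relations.
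\end{lemma}

\begin{proof}
Suppose that the nonzero entries of the relation are indexed by $A+l$, with $l\notin A$. Then $x_l=-\sum_{i\in A}x_i$ lies in $F_{J-l}\cap F_{J,A}=F_{J-l,A}$. Apply Lemma~\ref{lem:saturated} to $x_l\in W_{J-l}$. It shows that we can make $x_l$ zero by subtracting relations of the permitted kinds whose nonzero entries are indexed by $A+l$. Now induct on the number of nonzero entries.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:algebra}}

Set $W_I=F_I\cap\bigcup_{J\supset I}M_J$. This is a saturated submodule containing $M$. It suffices to prove that $W_I=M_I$ for $|I|\geq d$: that is (i), and (ii) then follows from Lemma~\ref{lem:relations}.

By Lemma~\ref{lem:saturated}(a), for $|J|\geq d$ the group $W_J$ is spanned by the $W_I$ with $I\subset J$ and $|I|=d$. The group $W_{[d]}$ is finitely generated, so it lies in some $M_{[n]}$. After relabeling, it follows that $W_J=M_J$ for all sufficiently large $|J|$. If the theorem fails, there is therefore some $n\geq d$ such that, with $I=[n]$ and $J=[n+1]$,
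\[W_I\neq M_I\qquad\text{and}\qquad W_J=M_J.\]

For $B\subset I$, let $\Phi_B$ be the group of homomorphisms $W_I\to\Q/\Z$ that vanish on $M_I$ and on $W_I\cap F_{I,B}$. We have $\Phi_\emptyset\neq0$. Choose a maximal $B$ with $\Phi_B\neq0$, and choose a nonzero $\phi\in\Phi_B$.

\para{Claim 1}
\emph{The homomorphism $\phi$ is invariant under $\Sp(H_{I\setminus B})$.}

This group acts on $\Phi_B$. Let $i\in I\setminus B$ and $t\in\SL(H_{\{i\}})$. The operator $t-1$ kills $F_{I-i}$ and preserves $F_{I,B}$, so it maps $F_{I,B+i}$ into $F_{I,B}$. Thus $\psi\circ(t-1)\in\Phi_{B+i}=0$ for every $\psi\in\Phi_B$. So $\SL(H_{\{i\}})$ acts trivially on $\Phi_B$, and the claim follows from \eqref{eq:normalgen}.

\medskip
For $j\in J$ define $\phi_j\colon W_{J-j}\to\Q/\Z$ as follows. If $j\in B$, put $\phi_j=0$. Otherwise, transport $\phi$ along a symplectic isomorphism $H_{J-j}\to H_I$ that is the identity on $H_B$. By Claim~1 the choice does not matter. Thus $\phi_{n+1}=\phi$, and $\phi_i=\phi_j\circ(ij)$ for $i,j\notin B$. For $j\notin B$, the map $\phi_j$ vanishes on $M_{J-j}$ and on $W_{J-j}\cap F_{J-j,B}$.

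\para{Claim 2}
\emph{Every relation $(x_j)$ in $W$ on $J$ satisfies $\sum_j\phi_j(x_j)=0$.}

By Lemma~\ref{lem:relations}, we need only check trivial relations and triangle relations. Let $x\in W_{J-i-j}$. If $i,j\notin B$, then $(ij)x=x$ and so $\phi_i(x)=\phi_j(x)$. If $i$ or $j$ lies in $B$, both values are zero. This handles trivial relations. For the triangle relation \eqref{eq:triangle} there are three cases, up to cyclic symmetry.

If $i,j\in B$, then $\phi_i=\phi_j=0$. Also $\phi_l(x_l)=0$, because either $l\in B$ or $x_l\in F_{J-l,B}$.

If $l\in B$ and $i,j\notin B$, then $\phi_l=0$. Since $(ij)x_i=-x_j$, the other two terms cancel.

If $i,j,l\notin B$, we show that each term vanishes. For $f\in\Sp(H_{\{i,j\}})$ we have
\[(f-1)y[i]=(f-1)(y[i]-y[l])\in W_J\cap F_{J-l}=W_{J-l}.\]
So we may define $\chi(f)=\phi_l\big((f-1)y[i]\big)$. By Claim~1 and the identity $ff'-1=f(f'-1)+(f-1)$, the map $\chi$ is a homomorphism. It vanishes on $\SL(H_{\{j\}})$, which fixes $y[i]$, so it is zero by \eqref{eq:normalgen}. Taking $f=(ij)$ gives $\phi_l(x_l)=0$. The other two terms vanish by symmetry, and Claim~2 is proved.

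\medskip
Now choose $x\in W_I$ with $\phi(x)\neq0$. Since $x\in W_J=M_J$ and $|J|>d$, we can write $x=\sum_{j\in J}m_j$ with $m_j\in M_{J-j}$. Applying Claim~2 to the relation $(m_1,\ldots,m_n,m_{n+1}-x)$ gives $\phi(x)=0$. This contradiction proves the theorem.\qed

\section{Mapping class groups}
\label{sec:mod}

\subsection{Subsurfaces and Johnson homomorphisms}
\label{sec:setup}

Take a disc $D$ and disjoint arcs of $\partial D$, indexed in order by $i\in\N$. To the $i^{\text{th}}$ arc attach two bands $A_i$ and $B_i$ with alternating feet. For finite $I\subset\N$ let
\[S_I=D\cup\bigcup_{i\in I}(A_i\cup B_i).\]
This is a surface of genus $|I|$ with one boundary component. We identify its first homology with $H_I$, and $\Sigma_g^1$ with $S_{[g]}$. Subsurfaces are considered up to isotopy, and we shrink them when convenient. For instance, $S_{[g-2]}$ and $S_{\{g-1,g\}}$ can be made disjoint. When we remove a subsurface, we remove its interior. A \emph{handle} is a one-holed torus in the interior of a surface. Let $X_1,X_2,\ldots$ be the disjoint handles determined by the pairs of bands.

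A subsurface of $S_J$ has \emph{type $I$} if it is connected, has one boundary component, and has first homology $H_I$. Every symplectic map $H_I\to H_J$ is induced by an orientation-preserving embedding $S_I\to S_J$, since mapping class groups surject onto symplectic groups. Any two subsurfaces of the same type differ by an element of the Torelli group; see the proof of \cite[Lemma~4.1]{CP}.

Let $\I(S)$ denote the Torelli group of a surface $S$ with one boundary component, and let $\I_I=\I(S_I)$. Let $G_I(k)$ be the $k^{\text{th}}$ term of the Johnson filtration of $\Mod(S_I)$, and let $G_I=G_I(1)$. In this section $G_I=\I_I$, but we keep the notation separate for use in \S\ref{sec:modp}. Apart from the definition of $G_I(k)$, the proof of Theorem~\ref{thm:main} uses only the following properties of the filtration.
\begin{enumerate}
\item[(J1)] The series $\gamma_n$ is respected by all group homomorphisms and contains the lower central series termwise. Moreover, $\gamma_k(\I_I)\subset G_I(k)$.
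\item[(J2)] For each $k$ there are a tensor functor $F$ of degree $\leq k+2$ and homomorphisms $\tau_k\colon G_I(k)\to F_I$ with kernel $G_I(k+1)$. They are natural for orientation-preserving embeddings $S_I\to S_J$, and $G_I$ acts trivially on $F_I$.
\item[(J3)] The group $G_J$ is normally generated by the $G_I$ with $I\subset J$ and $|I|\leq3$.
\item[(J4)] If $|J|\geq3$, then $G_J$ is generated by $\I_J$ and the $G_I$ with $I\subset J$ and $|I|\leq2$.
\end{enumerate}
Property (J2) implies that $[G_I,G_I(k)]\subset G_I(k+1)$.

For the ordinary filtration, (J2) is provided by the Johnson homomorphism \cite{Morita}. It sends $f$ to the map $[x]\mapsto[f(x)x^{-1}]$ in
\[\Hom\big(H_I,\gamma_{k+1}(\pi)/\gamma_{k+2}(\pi)\big)\subset\Hom\big(H_I,H_I^{\otimes k+1}\big)\cong H_I^{\otimes k+2},\]
where $\pi=\pi_1(S_I)$ and the isomorphism comes from $\omega$. Naturality holds because the fundamental group of a subsurface with one boundary component is a free factor, with a complementary factor carried by the complement. Property (J1) follows, (J4) is vacuous, and (J3) is contained in \cite[Proposition~4.5]{CP}.

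\subsection{Generating the Torelli group}

\para{Pushing a boundary component}
We recall the Birman exact sequence \cite[\S4.2]{FM}. Let $\beta$ be a boundary component of a surface $R$, and let $\widehat R$ be obtained by capping $\beta$ with a disc. Assume that $\widehat R$ has nonempty boundary or genus at least $2$. The map $\Mod(R)\to\Mod(\widehat R)$ is onto. Its kernel is a central extension of $\pi_1(\widehat R)$ by $\langle T_\beta\rangle$, with the basepoint in the capping disc. The elements lying over a loop push $\beta$ around that loop, and they are supported near the loop and $\beta$. The conjugation action of $\Mod(R)$ on the kernel induces the natural action on $\pi_1(\widehat R)$.

For a handle $X\subset\Sigma_g^1$, let $\Push(X)$ be this kernel for $R=\Sigma_g^1\setminus X$ and $\beta=\partial X$. It acts trivially on $\HH_1(X)$ and on $\HH_1(X)^\perp\cong\HH_1(\widehat R)$, so $\Push(X)\subset\I_g^1$.

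We also need the following theorem of Putman \cite{PutmanSmall}, which comes from the connectivity of the handle graph. Like the next proof, that paper analyzes curve stabilizers through the Birman exact sequence.

\begin{theorem}[Putman]
\label{thm:putman}
Let $g\geq4$, and let $\alpha$ and $\beta$ be simple closed curves that intersect once on the closed surface $\Sigma_g$. Then the Torelli group $\I_g$ is generated by the stabilizers in $\I_g$ of $\alpha$ and of $\beta$.
\end{theorem}

\begin{proposition}[Torelli generators]
\label{prop:generators}
For $g\geq4$, the group $\I_g^1$ is generated by
\[\I_{[g]-g},\qquad \I_{[g]-(g-1)},\qquad \I_{\{g-1,g\}},\]
and the groups $\Push(X)$ for handles $X\subset S_{\{g-1,g\}}$.
\end{proposition}

\begin{proof}
Let $\Gamma\subset\I_g^1$ be the subgroup that they generate.

\para{Step 1}
\emph{The kernel of $\I_g^1\to\I_g$ lies in $\Gamma$.}

Let $j\in\{g-1,g\}$. The Birman exact sequence gives
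\[\Mod(\Sigma_g^1\setminus X_j)=\Push(X_j)\cdot\Mod(S_{[g]-j}),\]
so every element of $\I_g^1$ supported away from $X_j$ lies in $\Gamma$. The kernel in question is generated by the boundary twist and by pushes of $\partial\Sigma_g^1$ around standard generators of $\pi_1(\Sigma_g)$. Each of these is supported away from $X_{g-1}$ or from $X_g$.

\medskip
Let $\alpha$ and $\beta$ be the core curves of $A_g$ and $B_g$, and let $Y=S_{[g-1]}\cup A_g$. The surface $Y$ has two boundary components. One is isotopic to $\alpha$, and we call it $\alpha$ as well. The complement of $Y$ in $\Sigma_g$ is an annulus with core $\alpha$, so every element of $\I_g$ that fixes $\alpha$ lifts to an element of $\I_g^1$ supported on $Y$. By Theorem~\ref{thm:putman}, Step~1, and the symmetry between $\alpha$ and $\beta$, it suffices to prove that every $f\in\I_g^1$ supported on $Y$ lies in $\Gamma$.

Let $U\subset\Mod(Y)$ be the kernel of capping $\alpha$. Then $\Mod(Y)=U\rtimes\Mod(S_{[g-1]})$, and
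\[U/\langle T_\alpha\rangle\cong\pi_1(S_{[g-2]})\ast\pi_1(S_{\{g-1\}}).\]
Let $U_1,U_2\subset U$ be the preimages of the two free factors. Thus $U_1$ is supported on $S_{[g-2]}\cup A_g$, and $U_2$ is supported on $R=S_{\{g-1\}}\cup A_g$. Let $P\subset\Push(X_{g-1})$ be the kernel of capping $\partial X_{g-1}$ in $\Mod(Y\setminus X_{g-1})$. Finally, let $\Pi$ be the group generated by the $U_2$-conjugates of $P$. Since $U_2$ is supported on $S_{\{g-1,g\}}$, we have $\Pi\subset\Gamma$.

\para{Step 2}
\emph{We have $U\subset\Pi\,U_2\,U_1$.}

Shrink $R$ away from the outer boundary of $Y$. The surface $R\setminus X_{g-1}$ is a pair of pants, which becomes a collar of $\alpha$ when $\partial X_{g-1}$ is capped. Hence
\[\Mod(Y\setminus X_{g-1})=P\cdot\Mod(Y\setminus R).\]
The second factor normalizes $P$ and commutes with $U_2$. So $\Mod(Y\setminus X_{g-1})$ normalizes $\langle P,U_2\rangle=\Pi\,U_2$. In particular $U_1$ does. Thus $\Pi\,U_2\,U_1$ is a group, and it contains $U=\langle U_1,U_2\rangle$.

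\para{Step 3}
\emph{Every $f\in\I_g^1$ supported on $Y$ lies in $\Gamma$.}

By Step~2 we can write $f=q\,u_2u_1f'$ with $q\in\Pi$, with $u_i\in U_i$, and with $f'\in\Mod(S_{[g-1]})$. The group $\HH_1(Y)$ is the subgroup $[\alpha]^\perp$ of $H_{[g]}$, and $U$ acts trivially on $[\alpha]^\perp/\langle[\alpha]\rangle=H_{[g-1]}$. It follows that $f'\in\I_{[g-1]}\subset\Gamma$, and hence that $u_2u_1\in\I_g^1$.

Now $u_2$ fixes $[\alpha]$ and acts trivially on $H_{[g-2]}$. It acts on homology as $u_1^{-1}$ does, so it is also trivial on $H_{\{g-1\}}$. Therefore $u_2$ fixes $[\alpha]^\perp$ pointwise, and so acts on homology as some power $T_\alpha^m$. Then
\[u_2T_\alpha^{-m}\in\I_{\{g-1,g\}}\qquad\text{and}\qquad T_\alpha^mu_1\in\I_{[g]-(g-1)},\]
and $f\in\Gamma$.
\end{proof}

\subsection{Commutators with handle pushes}

The next lemma is classical. The proof uses a deletion argument due to Higman; see \cite[Chapter~3]{Neumann}.

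\begin{lemma}
\label{lem:free}
Let $\pi$ be a free group with a given finite basis. Then $\gamma_n(\pi)$ is normally generated by the groups $\gamma_n(\langle\mathcal Y\rangle)$, where $\mathcal Y$ ranges over the sets of at most $n$ basis elements.
\end{lemma}

\begin{proof}
Let $K$ be the normal closure of these groups. It contains all $n$-fold commutators of basis elements, so it contains the $n^{\text{th}}$ term of the lower central series. We prove that $\gamma_n(\langle\mathcal Y\rangle)\subset K$ for every subset $\mathcal Y$ of the basis, by induction on $|\mathcal Y|$.

Suppose $|\mathcal Y|>n$ and $w\in\gamma_n(\langle\mathcal Y\rangle)$. For $y\in\mathcal Y$, let $r_y$ be the retraction killing $y$. Replace $w$ by $w\,r_y(w)^{-1}$ for each $y$ in turn. By induction, this does not change $w$ modulo $K$. The resulting element is killed by every $r_y$, so every nonconstant monomial in its Magnus expansion contains all the letters of $\mathcal Y$. It thus lies in the $|\mathcal Y|^{\text{th}}$ term of the lower central series, and hence in $K$.
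\end{proof}

\begin{lemma}
\label{lem:push}
Let $g\geq k+4$, and let $X\subset S_{\{g-1,g\}}$ be a handle. There are subsurfaces $S^1,\ldots,S^{g-2}$ of $\Sigma_g^1$ containing $X$, with $S^i$ of type $[g]-i$, that have the following property. For all $w\in\Push(X)$ and $z\in G_{[g-2]}(k)$, we have
\[[w,z]=\nu\,T_{\partial X}^m,\]
where $m\in\Z$ and $\nu$ lies in the normal closure in $\I_g^1$ of the groups $\gamma_{k+1}(\I(S^i))$.
\end{lemma}

\begin{proof}
Let $\widehat\Sigma$ be obtained from $\Sigma_g^1$ by replacing $X$ with a disc, and let $\widehat\pi$ be its fundamental group, based in that disc. We have an orthogonal splitting
\[\HH_1(\widehat\Sigma)=\HH_1(X)^\perp=H_{\{1\}}\oplus\cdots\oplus H_{\{g-2\}}\oplus H'\]
with $H'$ of rank $2$. Present $\widehat\Sigma$ as a central disc with $g-1$ pairs of bands realizing this splitting, with the capping disc inside the central disc. The bands give a basis of $\widehat\pi$. Let $S^i$ be the result of deleting the $i^{\text{th}}$ pair of bands and putting $X$ back. It has type $[g]-i$.

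Write $u\mapsto\bar u$ for the surjection $\Push(X)\to\widehat\pi$, whose kernel is $\langle T_{\partial X}\rangle$. Since $\widehat\pi$ is free, there is a homomorphic section $s$. The element $z$ is supported on a subsurface disjoint from $X$ and lies in the $k^{\text{th}}$ term of the filtration of that subsurface. So it normalizes $\Push(X)$ and acts trivially on $\widehat\pi/\gamma_{k+1}(\widehat\pi)$. Hence $u=[w,z]$ lies in $\Push(X)$ and $\bar u\in\gamma_{k+1}(\widehat\pi)$.

Put $\nu=s(\bar u)$, so that $u=\nu\,T_{\partial X}^m$ for some $m$. By Lemma~\ref{lem:free}, the element $\bar u$ is a product of conjugates of elements of groups $\gamma_{k+1}(\langle\mathcal Y\rangle)$ with $|\mathcal Y|\leq k+1<g-2$. Each such $\mathcal Y$ misses the $i^{\text{th}}$ pair of bands for some $i\leq g-2$. Then $s(\langle\mathcal Y\rangle)\subset\I(S^i)$, and so $s(\gamma_{k+1}(\langle\mathcal Y\rangle))\subset\gamma_{k+1}(\I(S^i))$. The conjugating elements lie in $s(\widehat\pi)\subset\I_g^1$, which finishes the proof.
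\end{proof}

\subsection{Generating the Johnson filtration}

The following proposition implies the generation statement in Theorem~\ref{thm:main}, since the Torelli group carries each $S_I$ to homologically standard subsurfaces.

\begin{proposition}
\label{prop:main}
For all $k\geq1$ and all finite $J\subset\N$, the group $G_J(k)$ is the normal closure in $G_J$ of the groups $G_I(k)$ with $I\subset J$ and $|I|\leq k+2$.
\end{proposition}

\begin{proof}
The case $k=1$ is (J3). Assume the proposition for $k$. The statement for $k+1$ is trivial if $|J|\leq k+3$, so take $J=[g]$ with $g\geq k+4$. Write $G=G_{[g]}$ and $G(k)=G_{[g]}(k)$. Let $N\subset G(k+1)$ be the normal closure in $G$ of the groups $G_I(k+1)$ with $I\subsetneq[g]$. By induction on $g$, it is enough to show that $N=G(k+1)$.

Note that $N$ contains the $(k+1)^{\text{st}}$ term of the filtration of every subsurface of type $I\subsetneq[g]$. In particular, $N$ is normalized by any mapping class that permutes the summands $H_{\{i\}}$.

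\para{Claim 1}
\emph{We have $[G,G(k)]\subset N$.}

Since $k+2\leq g-2$, the group $G(k)$ is normally generated by the $G_I(k)$ with $|I|=g-2$. We must show that these are central in $G/N$. By the preceding remark we may take $I=[g-2]$. Let $z\in G_{[g-2]}(k)$.

By Proposition~\ref{prop:generators} and (J4), the group $G$ is generated by the elements $w$ of the following three kinds.
\begin{itemize}
\item $w\in G_{\{g-1,g\}}$. Then $w$ commutes with $z$.
\item $w\in G_{[g]-j}$ with $j\in\{g-1,g\}$. Then $[w,z]\in G_{[g]-j}(k+1)\subset N$.
\item $w\in\Push(X)$ for a handle $X\subset S_{\{g-1,g\}}$. Write $[w,z]=\nu\,T_{\partial X}^m$ as in Lemma~\ref{lem:push}. By (J1) we have $\nu\in N$. Since $[w,z]\in G(k+1)$, it follows that $T_{\partial X}^m\in G(k+1)$. This element is supported on $S^1$, so by (J2) it lies in the $(k+1)^{\text{st}}$ term of the filtration of $S^1$, and hence in $N$.
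\end{itemize}
This proves Claim~1.

\para{Claim 2}
\emph{The map $G(k)/N\to F_{[g]}$ induced by $\tau_k$ is injective.}

Let $M_I=\tau_k(G_I(k))$. By (J2), this is a submodule of a tensor functor of degree $\leq k+2$. By the inductive hypothesis on $k$, it satisfies the assumption of Theorem~\ref{thm:algebra} with $d=k+2$.

By Claim~1, the group $V=G(k)/N$ is central in $G/N$. So it is abelian and is generated by the images of the groups $G_{[g]-j}(k)$. For $I\subsetneq[g]$ we have $G_I(k+1)\subset N$, so the map $G_I(k)\to V$ factors through a homomorphism $s_I\colon M_I\to V$. These homomorphisms are compatible with inclusions. Thus every $v\in V$ can be written as
\[v=\sum_{j=1}^g s_{[g]-j}(x_j),\qquad x_j\in M_{[g]-j}.\]
If $\tau_k(v)=0$, then $(x_j)$ is a relation in $M$ on $[g]$. Since $g\geq d+2$, Theorem~\ref{thm:algebra}(ii) says that it is a sum of trivial relations. Each of these contributes zero to $v$, so $v=0$.

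\medskip
The kernel of the map in Claim~2 is $G(k+1)/N$, so $N=G(k+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:image}]
By Proposition~\ref{prop:main}, Theorem~\ref{thm:algebra}(i) applies to $M_I=\tau_k(G_I(k))$ with $d=k+2$.
\end{proof}

\begin{proof}[Proof of the generation statement in Theorem~\ref{thm:lcs}]
We show that $\gamma_k(\I_g^1)$ is the normal closure in $\I_g^1$ of the $\gamma_k(\I_I)$ with $|I|\leq k+2$, by the same double induction. Let $g\geq k+4$, and let $N$ now be the normal closure of the $\gamma_{k+1}(\I_I)$ with $I\subsetneq[g]$. Since $\gamma_{k+1}(\I_g^1)=[\I_g^1,\gamma_k(\I_g^1)]$, only the analogue of Claim~1 is needed, with $z\in\gamma_k(\I_{[g-2]})$.

Its proof is unchanged, except that we must show that $T_{\partial X}^m\in\gamma_{k+1}(\I_g^1)$ implies $T_{\partial X}^m\in N$. If $k\geq2$ then $m=0$, because $\tau_2(T_{\partial X})$ has infinite order. If $k=1$, we use Johnson's theorem \cite{JohnsonIII} that in genus at least $3$, a twist about the boundary of a handle has order exactly $2$ in the abelianization of the Torelli group. Applied to $\Sigma_g^1$, it shows that $m$ is even. Applied to $S^1$, it then shows that $T_{\partial X}^m\in\gamma_2(\I(S^1))\subset N$.
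\end{proof}

\section{Mod-$p$ filtrations}
\label{sec:modp}

Now let $\gamma_n$ be the Stallings or the Zassenhaus series, and let $G_I(k)$ be the corresponding filtration. Then $G_I$ is the level-$p$ subgroup of $\Mod(S_I)$, which carries $S_{I'}$ to a $\Z/p$-homologically standard subsurface for each $I'\subset I$. The generation statement in Theorem~\ref{thm:modp} will therefore follow from Proposition~\ref{prop:main} once we verify (J1)--(J4).

Property (J3) is contained in \cite[Proposition~5.3]{CP}. Property (J4) follows from \cite[Lemma~5.4]{CP}, which gives generators for the level-$p$ subgroup of $\Sp_{2g}(\Z)$ that each involve at most two indices.

For (J2) we use Cooper's mod-$p$ Johnson homomorphisms \cite{Cooper}, in the following form. Let $\pi=\pi_1(S_I)$. In the Zassenhaus case, let $\fa$ be the augmentation ideal of $(\Z/p)[\pi]$. In the Stallings case, let $\fa\subset\Z[\pi]$ be generated by $p$ and the augmentation ideal. In both cases $\gamma_n(\pi)=\pi\cap(1+\fa^n)$; see \cite{ChapmanEfrat} for these classical results and their history. So $\gamma_n(\pi)/\gamma_{n+1}(\pi)$ embeds in $\fa^n/\fa^{n+1}$. The Magnus expansion identifies the latter, naturally in $\pi$, with $E_n(H_I)$, where
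\[E_n(V)=\Z/p\otimes V^{\otimes n}\quad\text{(Zassenhaus)},\qquad E_n(V)=\bigoplus_{r=0}^n\Z/p\otimes V^{\otimes r}\quad\text{(Stallings)}.\]
The formula in \S\ref{sec:setup} then defines $\tau_k$ with values in $\Hom(H_I,E_{k+1}(H_I))\cong H_I\otimes E_{k+1}(H_I)$. This is a tensor functor of degree $\leq k+2$ on which the level-$p$ subgroup acts trivially, and (J2) follows as before.

It remains to check the inclusion in (J1). By (J2), the quotient $G_I(k)/G_I(k+1)$ is central in $G_I/G_I(k+1)$ and is killed by $p$. This gives $\gamma_k^S(G_I)\subset G_I(k)$. In the Zassenhaus case, $f\in G_I(k)$ if and only if $(f-1)\fa^n\subset\fa^{n+k}$ for all $n\geq1$. Since $f^p-1=(f-1)^p$ on $(\Z/p)[\pi]$, the $p^{\text{th}}$ power of an element of $G_I(k)$ lies in $G_I(pk)$. Together with centrality, this gives $\gamma_k^Z(G_I)\subset G_I(k)$.

\section{Lower bounds on the genus}
\label{sec:lower}

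We now prove the optimality statements in Theorems~\ref{thm:main}, \ref{thm:lcs}, and \ref{thm:modp}. Let $g\geq k+2$. By naturality, if $f$ is supported on a homologically standard subsurface of genus at most $k+1$, then every monomial in $\tau_k(f)$ involves at most $k+1$ distinct indices. The same holds in the mod-$p$ cases, where the target of $\tau_k$ depends only on homology mod $p$.

The group $\gamma_k(\I_g^1)$ lies in the $k^{\text{th}}$ term of each of our filtrations. On this group, the component of the mod-$p$ Johnson homomorphism in tensor degree $k+2$ is the reduction of the integral one. It therefore suffices to find $z\in\gamma_k(\I_g^1)$ such that the integral tensor $\tau_k(z)$ contains a monomial with $k+2$ distinct indices and coefficient $\pm1$.

Regard the values of $\tau_k$ as derivations of the free Lie ring on $H_{[g]}$. Group commutators then correspond to brackets of derivations \cite{Morita}. By \cite{JohnsonAbelian}, the image of $\tau_1$ is spanned by the \emph{tripods}
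\begin{equation}
\label{eq:tripod}
t(u,[v,w])\colon\quad h\longmapsto\omega(u,h)[v,w]+\omega(v,h)[w,u]+\omega(w,h)[u,v].
\end{equation}
Put $D_i=t(a_i,[a_k,b_k])$ for $1\leq i<k$, and put $D_k=t(a_k,[a_{k+1},a_{k+2}])$. There is some $z\in\gamma_k(\I_g^1)$ with $\tau_k(z)=[D_1,[D_2,\ldots[D_{k-1},D_k]\ldots]]$.

We have $D_k(b_{k+1})=[a_{k+2},a_k]$. For $i<k$, the derivation $D_i$ sends $a_k$ to $[a_k,a_i]$, and it kills $b_{k+1}$ and all the other $a_j$. Hence
\[\tau_k(z)(b_{k+1})=D_1\cdots D_k(b_{k+1})=\big[a_{k+2},[\cdots[[a_k,a_1],a_2],\ldots,a_{k-1}]\big].\]
So the monomial $a_{k+1}\otimes a_{k+2}\otimes a_k\otimes a_1\otimes\cdots\otimes a_{k-1}$ occurs in $\tau_k(z)$ with coefficient $\pm1$. This completes the proofs of Theorems~\ref{thm:main}, \ref{thm:lcs}, and \ref{thm:modp}.

\section{Arbitrary subsurfaces}
\label{sec:half}

\subsection{Symplectic derivations}

Let $V$ be a symplectic vector space over $\Q$; its \emph{genus} is $\frac12\dim V$. Let $\Lie(V)=\bigoplus_n\Lie_n(V)$ be the free Lie algebra. A derivation of $\Lie(V)$ is \emph{symplectic} if it kills $\sum_i[a_i,b_i]$, and it has \emph{degree} $k$ if it maps $V$ into $\Lie_{k+1}(V)$.

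We use the standard description of symplectic derivations by trees \cite{Kontsevich,GL}. Joining the roots of two Lie monomials $x$ and $y$ gives a tree $t(x,y)$ with leaves labeled by $V$. The symbol $t$ is bilinear and satisfies
\[t(x,y)=t(y,x),\qquad t([x,y],z)=t(x,[y,z]).\]
For each leaf $\ell$, with label $v_\ell$, these rules rewrite the tree as $t(v_\ell,x_\ell)$. The tree acts as the symplectic derivation $h\mapsto\sum_\ell\omega(v_\ell,h)x_\ell$, extending \eqref{eq:tripod}. For every symplectic derivation $D$,
\begin{equation}
\label{eq:bracket}
[D,t(x,y)]=t(Dx,y)+t(x,Dy).
\end{equation}

Let $\ft(V)=\bigoplus_{k\geq1}\ft_k(V)$ be the Lie algebra generated by the tripods, and let $\fg(V)=\mathfrak{sp}(V)\oplus\ft(V)$. This is a graded Lie algebra whose degree zero part is spanned by the $t(u,v)$ with $u,v\in V$. A symplectic subspace $W\subset V$ gives an inclusion $\fg(W)\subset\fg(V)$. A theorem of Hain \cite{Hain}, also discussed in \cite{HainSurvey}, states that
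\begin{equation}
\label{eq:hain}
\tau_k(\I_g^1(k))\otimes\Q=\ft_k(H_{[g]}\otimes\Q)\qquad\text{for all $g\geq3$ and $k\geq1$.}
\end{equation}

\begin{lemma}
\label{lem:even}
Let $(a,b)$, $(w,w^*)$, and $(x,y)$ be mutually orthogonal pairs in $V$ with $\omega(a,b)=\omega(w,w^*)=\omega(x,y)=1$. Then $t(w,\ad_b^na)\in\fg(V)$ for all even $n\geq2$.
\end{lemma}

\begin{proof}
Write $\fg=\fg(V)$, and abbreviate $\ad_b^jv$ to $b^jv$. For $v\in\{b,x\}$, the tripod $t(v,[w,w^*])$ sends $w$ to $[w,v]$ and kills $b$ and $x$. Bracketing $t(w,x)$ repeatedly with these two tripods shows that $t(w,\eta)\in\fg$ for every $\eta$ in the ideal generated by $x$ in the free Lie algebra on $b$ and $x$. In particular, $\fg$ contains $t(w,b^jx)$ and $t(w,[b^ix,b^jx])$. Likewise it contains $t(w,b^2y)$. Bracketing the latter with $t(w^*,y)$ gives $t(y,b^2y)\in\fg$.

Define a linear map $\theta$ on $\Q[\lambda,\mu]$ by $\theta(\lambda^i\mu^j)=t(w,[b^iy,b^jx])$, and let $\mathcal P=\theta^{-1}(\fg)$. We claim that $\mathcal P$ contains every homogeneous polynomial of odd degree.

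First, $\theta((\lambda+\mu)^i)=\pm t(b^iw,[x,y])$. Up to sign, this is obtained from the tripod $t(w,[x,y])$ by bracketing $i$ times with $t(b,[w,w^*])$. So $(\lambda+\mu)^i\in\mathcal P$.

Next, for $r\in\{0,2\}$ the element $t(y,b^ry)\in\fg$ sends $x$ to $-2b^ry$ and kills $w$ and $b$. Its bracket with $t(w,[b^ix,b^jx])$ is $-2\theta(\lambda^r(\lambda^i\mu^j-\lambda^j\mu^i))$. So $\mathcal P$ contains $q$ and $\lambda^2q$ for every antisymmetric polynomial $q$. It therefore also contains
\[(\lambda^2-\mu^2)q=2\lambda^2q-(\lambda^2+\mu^2)q.\]
We have now accounted for $(\lambda+\mu)^i(\lambda-\mu)^j$ when $j=0$, when $j$ is odd, and when $j\geq2$ is even and $i\geq1$. The claim follows.

Finally, $t(a,y)$ sends $b$ to $y$, sends $x$ to $-a$, and kills $w$. Thus
\[[t(a,y),t(w,b^nx)]=-t(w,b^na)+\theta\Big(\sum_{i+j=n-1}(\lambda+\mu)^i\mu^j\Big).\]
The left side lies in $\fg$. So does the last term, since $n-1$ is odd.
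\end{proof}

\subsection{Infinitesimal pushing maps}

Let $W\subset V$ be a symplectic subspace, and let $a,b\in W^\perp$ satisfy $\omega(a,b)=1$. We work in the degree completions of our Lie algebras. Let $A$ be one of the two elements
\begin{equation}
\label{eq:A}
[a,b]\qquad\text{or}\qquad\frac{\ad_b}{e^{\ad_b}-1}(a)=a-\tfrac12[b,a]+\cdots.
\end{equation}
The second series is familiar from genus one monodromy \cite{CEE}. Let $\rho$ be the Lie algebra homomorphism on $\Lie(W)$ defined by $\rho(w)=t(w,A)$ for $w\in W$. The two choices of $A$ are algebraic models for pushing a handle and for pushing one side of a nonseparating curve.

\begin{lemma}
\label{lem:rho}
Let $c=t(A,A)$. For $u,v\in W$ we have $\rho([u,v])=t([u,v],A)+\omega(u,v)c$. For $z\in\ft_j(W)$ with $j\geq2$ and $\xi\in\Lie(W)$, we have $[z,\rho(\xi)]=\rho(z\xi)$.
\end{lemma}

\begin{proof}
Let $w\in W$ and $D=\rho(w)$. We first show that
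\begin{equation}
\label{eq:moment}
DA=[A,w].
\end{equation}
We have $Dv=\omega(w,v)A$ for $v\in W$, so $D$ sends the symplectic element $\sum_i[a_i,b_i]$ of $W$ to $-[A,w]$. Since $D$ is symplectic, $D[a,b]=[A,w]$. This proves \eqref{eq:moment} for the first choice of $A$.

For the second choice, $Db=\frac{\ad_b}{1-e^{-\ad_b}}(w)$. By the formula for the derivative of the exponential, $D(e^b)=e^bw$. Applying $D$ to the identity $e^bAe^{-b}-A=[b,a]$ now gives
\[(e^{\ad_b}-1)\big(DA+[w,A]\big)=0.\]
The lowest-order term of $DA+[w,A]$ thus commutes with $b$, so it is a multiple of $b$. As every term of $DA+[w,A]$ involves $w$, we obtain \eqref{eq:moment}.

By \eqref{eq:bracket} and \eqref{eq:moment},
\[[\rho(u),\rho(v)]=\omega(u,v)c+t(v,[A,u])=\omega(u,v)c+t([u,v],A),\]
which is the first assertion. Also $[\rho(u),c]=2t([A,u],A)=0$. So $c$ commutes with the image of $\rho$, and it clearly commutes with $\ft(W)$.

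For $z\in\ft(W)$ put $\delta_z(\xi)=[z,\rho(\xi)]-\rho(z\xi)$. If $z$ is a tripod and $w\in W$, then $[z,\rho(w)]=t(zw,A)$ with $zw\in\Lie_2(W)$, so $\delta_z(w)\in\Q c$ by the first assertion. The map $\delta_z$ is a derivation along $\rho$, so it vanishes on $\Lie_n(W)$ for $n\geq2$. Now use the identity
\[\delta_{[z,z']}(\xi)=[z,\delta_{z'}(\xi)]-[z',\delta_z(\xi)]+\delta_z(z'\xi)-\delta_{z'}(z\xi).\]
By induction on the degree, all four terms vanish for $z,z'\in\ft(W)$. This proves the second assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:half}}

Set $h_k=\lfloor k/2\rfloor+2$, so that $h_k-1=\lceil(k+1)/2\rceil$.

\begin{proposition}
\label{prop:half}
For $k\geq2$, the space $\ft_k(V)$ is spanned by the $\ft_k(W)$ for symplectic subspaces $W\subset V$ of genus at most $h_k$.
\end{proposition}

\begin{proof}
We may assume that $V$ has genus greater than $h_k$. For $k=2$, the result follows from \eqref{eq:hain}, since $\I_g^1(2)$ is generated by separating twists of genus $1$ and $2$ \cite{JohnsonII}. Let $k\geq3$, and let $\mathfrak n$ be the span in question. By induction, $\ft_k(V)$ is spanned by brackets $[z,D]$, where $D$ is a tripod and $z\in\ft_{k-1}(W)$ for some $W$ of genus $h_k$.

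We may assume that each label of $D$ lies in $W$ or in $W^\perp$. If all three lie in $W$, then $[z,D]\in\ft_k(W)$. If none does, then $[z,D]=0$. By linearity two cases remain, in which $u,v\in W$ and $a,b\in W^\perp$ with $\omega(a,b)=1$.
\begin{itemize}
\item $D=t(u,[a,b])$. Take the first choice of $A$ in \eqref{eq:A}. By Lemma~\ref{lem:rho}, we have $[z,D]=\rho(zu)$.
\item $D=t([u,v],a)$. Take the second choice of $A$. By Lemma~\ref{lem:rho}, we have $[z,t([u,v],A)]=\rho(z[u,v])$. The degree $k$ part of the left side is $[z,D]$.
\end{itemize}
In both cases, $[z,D]$ is the degree $k$ part of $\rho(\xi)$ for some $\xi\in\Lie_n(W)$ with $n\leq k+1$.

A generic $n$-tuple of vectors of $W$ lies in a symplectic subspace $W'\subset W$ of genus $h_k-1\geq2$, and brackets of generic tuples span $\Lie_n(W)$. So $\xi$ is a sum of elements $\xi'\in\Lie_n(W')$ for various such $W'$. Put $V'=W'\oplus\langle a,b\rangle$, which has genus $h_k$.

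For $w\in W'$, every homogeneous part of $\rho(w)$ lies in $\fg(V')$. This is clear for the first choice of $A$. For the second it follows from Lemma~\ref{lem:even}, because the series $s/(e^s-1)$ has no terms of odd degree greater than $1$. Hence the degree $k$ part of $\rho(\xi')$ lies in $\ft_k(V')\subset\mathfrak n$, and so $[z,D]\in\mathfrak n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
We may assume that $g>h_k$. Let $N$ be the subgroup of $\I_g^1(k)$ generated by the elements in the theorem. It is normal in $\Mod_g^1$. By \eqref{eq:hain} in genus $h_k\geq3$, the space $\tau_k(N)\otimes\Q$ contains $\ft_k(H_{[h_k]}\otimes\Q)$. It is invariant under $\Sp_{2g}(\Z)$, and hence under $\Sp_{2g}(\Q)$ by Zariski density. By Proposition~\ref{prop:half}, it equals $\ft_k(H_{[g]}\otimes\Q)$.

Since $N$ is normal and $\ft_{j+1}=[\ft_1,\ft_j]$, induction shows that $\tau_j(N\cap\I_g^1(j))$ spans $\ft_j(H_{[g]}\otimes\Q)$ for all $j\geq k$. By \eqref{eq:hain}, the group $N\cap\I_g^1(j)$ therefore has finite-index image in the finitely generated abelian group $\I_g^1(j)/\I_g^1(j+1)$. Applying this for $k\leq j<m$ proves the theorem.
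\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{Bahran}
C. Bahran, Regularity and stable ranges of FI-modules, \emph{J. Algebra} 641 (2024), 429--497.

\bibitem{CEE}
D. Calaque, B. Enriquez, and P. Etingof, Universal KZB equations: the elliptic case, in \emph{Algebra, arithmetic, and geometry, Vol.~I}, Progr. Math. 269, Birkh\"auser, 2009, 165--266.

\bibitem{ChapmanEfrat}
M. Chapman and I. Efrat, Filtrations of free groups arising from the lower central series, \emph{J. Group Theory} 19 (2016), 405--433.

\bibitem{CE}
T. Church and J. Ellenberg, Homology of FI-modules, \emph{Geom. Topol.} 21 (2017), 2373--2418.

\bibitem{CEFN}
T. Church, J. Ellenberg, B. Farb, and R. Nagpal, FI-modules over Noetherian rings, \emph{Geom. Topol.} 18 (2014), 2951--2984.

\bibitem{CEP}
T. Church, M. Ershov, and A. Putman, On finite generation of the Johnson filtrations, \emph{J. Eur. Math. Soc.} 24 (2022), 2875--2914.

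\bibitem{CMNR}
T. Church, J. Miller, R. Nagpal, and J. Reinhold, Linear and quadratic ranges in representation stability, \emph{Adv. Math.} 333 (2018), 1--40.

\bibitem{CP}
T. Church and A. Putman, Generating the Johnson filtration, \emph{Geom. Topol.} 19 (2015), 2217--2255. arXiv:1311.7150.

\bibitem{Cooper}
J. Cooper, Two mod-$p$ Johnson filtrations, \emph{J. Topol. Anal.} 7 (2015), 309--343.

\bibitem{EH}
M. Ershov and S. He, On finiteness properties of the Johnson filtrations, \emph{Duke Math. J.} 167 (2018), 1713--1759.

\bibitem{FM}
B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem{GL}
S. Garoufalidis and J. Levine, Tree-level invariants of three-manifolds, Massey products and the Johnson homomorphism, in \emph{Graphs and patterns in mathematics and theoretical physics}, Proc. Sympos. Pure Math. 73, Amer. Math. Soc., 2005, 173--203.

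\bibitem{Hain}
R. Hain, Infinitesimal presentations of the Torelli groups, \emph{J. Amer. Math. Soc.} 10 (1997), 597--651.

\bibitem{HainSurvey}
R. Hain, Johnson homomorphisms, \emph{EMS Surv. Math. Sci.} 7 (2020), 33--116.

\bibitem{JohnsonFirst}
D. Johnson, Homeomorphisms of a surface which act trivially on homology, \emph{Proc. Amer. Math. Soc.} 75 (1979), 119--125.

\bibitem{JohnsonAbelian}
D. Johnson, An abelian quotient of the mapping class group $\mathcal I_g$, \emph{Math. Ann.} 249 (1980), 225--242.

\bibitem{JohnsonII}
D. Johnson, The structure of the Torelli group II, \emph{Topology} 24 (1985), 113--126.

\bibitem{JohnsonIII}
D. Johnson, The structure of the Torelli group III, \emph{Topology} 24 (1985), 127--144.

\bibitem{Kontsevich}
M. Kontsevich, Formal (non)commutative symplectic geometry, in \emph{The Gelfand Mathematical Seminars, 1990--1992}, Birkh\"auser, 1993, 173--187.

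\bibitem{Morita}
S. Morita, Abelian quotients of subgroups of the mapping class group of surfaces, \emph{Duke Math. J.} 70 (1993), 699--726.

\bibitem{Neumann}
H. Neumann, \emph{Varieties of groups}, Springer, 1967.

\bibitem{Patzt}
P. Patzt, Representation stability for filtrations of Torelli groups, \emph{Math. Ann.} 372 (2018), 257--298.

\bibitem{PutmanSmall}
A. Putman, Small generating sets for the Torelli group, \emph{Geom. Topol.} 16 (2012), 111--125.

\bibitem{PutmanCongruence}
A. Putman, Stability in the homology of congruence subgroups, \emph{Invent. Math.} 202 (2015), 987--1027.

\bibitem{PutmanH2}
A. Putman, Calculating the second rational cohomology group of the Torelli group, preprint 2026, arXiv:2604.24733.

\end{thebibliography}
\end{document}
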